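# The maximum number of spanning trees of a planar graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Kenyon's conjecture that a planar graph with $m$ edges has at most $e^{2Cm/\pi}=(1.7916\ldots)^m$ spanning trees, where $C$ is Catalan's constant. This follows from a weighted inequality, which also shows that a simple planar graph with $n$ vertices has at most $(5.0295\ldots)^{n-1}$ spanning trees. Both constants are best possible. The main tool is a product formula, at a root of unity, for superpositions of perfect matchings. The formula also gives a planar improvement of Schrijver's lower bound for perfect matchings, and a bound on the Kashaev invariants of an alternating link in terms of its determinant.

## 1. Introduction

Graphs are finite and may have loops and multiple edges, unless they are called simple. Let $\tau(G)$ be the number of spanning trees of $G$.

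Mullin showed that the sum of $\tau(G)$ over all rooted planar maps with $m$ edges is a product of two Catalan numbers. Bernardi [1] explained this bijectively, by encoding a spanning tree as an orientation of the map. We use the same encoding to answer the corresponding extremal question: how large can $\tau(G)$ be?

### Previous results

Let $C=0.91596\ldots$ be Catalan's constant. Large square grids with $m$ edges have $e^{(2C/\pi+o(1))m}$ spanning trees.

* Kenyon [9, Problem 2] asked for the supremum of $\tau(G)^{1/m}$ over planar graphs. His conjecture that the square grid is optimal is stated in [4, Conjecture 2.3] and studied further in [3]. Champanerkar, Kofman and Purcell [4] showed that it is equivalent to their conjectured bound on the determinant of a link in terms of its crossing number. The best previous upper bound known to me is Stoimenow's $1.8393^m$ [21].
* For simple planar graphs with $n$ vertices, Ribó Mor and Rote [17] placed the optimal growth constant between $5.0295\ldots$ and $16/3$. Buchin and Schulz [2] lowered the upper bound to $5.2852$. They obtained $3.4162$ for 3-connected triangle-free planar graphs.

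### New results

Put
$$\operatorname{Ti}(c)=\int_0^c\frac{\arctan t}{t}\,dt,\qquad \Lambda(\theta)=-\int_0^\theta\log(2\sin t)\,dt\quad(0\le\theta\le\pi).$$
Then $\operatorname{Ti}(1)=C$ and $\Lambda(\pi-\theta)=-\Lambda(\theta)$. Differentiation gives
$$\operatorname{Ti}(\tan\theta)=\theta\log\tan\theta+\Lambda(\theta)+\Lambda(\tfrac\pi2-\theta).\tag{1}$$

**Theorem 1.** *For every connected planar graph $G$ with positive edge weights $c_e$,*
$$\sum_{T}\ \prod_{e\in T}c_e\ \le\ \exp\Big(\frac2\pi\sum_{e\in E(G)}\operatorname{Ti}(c_e)\Big),$$
*where $T$ runs over the spanning trees of $G$.*

By (1), the right side is Kenyon's local formula [10] for the Laplacian determinant of a periodic isoradial graph with critical weights. Theorem 1 says that this formula is an upper bound for all planar graphs and all weights.

**Corollary 2.** *Let $G$ be a connected planar graph with $n$ vertices and $m\ge1$ edges.*

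1. *(Kenyon's conjecture.) $\tau(G)<e^{2Cm/\pi}$.*
2. *With $\theta=\pi(n-1)/(2m)$, we have $\log\tau(G)\le\frac{2m}{\pi}\big(\Lambda(\theta)+\Lambda(\frac\pi2-\theta)\big)$.*
3. *If $G$ is simple, then $\tau(G)\le\lambda^{n-1}$, where $\lambda=e^{15\Lambda(\pi/3)/\pi}=5.0295\ldots$ If $G$ is also triangle-free, $\lambda$ can be replaced by $e^{4C/\pi}=3.2099\ldots$*

*Moreover, a link $K$ with crossing number $m$ satisfies $\det K\le e^{v_{\rm oct}m/2\pi}$, where $v_{\rm oct}=4C$ is the volume of the regular ideal octahedron. The exponential growth constants in parts 1 and 3 and in this last bound are best possible.*

The method also gives lower bounds. A *fractional perfect matching* is a nonnegative function on the edges whose sum at each vertex is $1$.

**Theorem 3.** *Let $\Gamma$ be a planar bipartite graph with positive edge weights $c_e$, and let $p$ be a fractional perfect matching. Then*
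$$\log\sum_M\prod_{e\in M}c_e\ \ge\ \sum_e\Big(p_e\log c_e+\frac1\pi\Lambda(\pi p_e)\Big),$$
*where $M$ runs over the perfect matchings. In particular, a $d$-regular planar bipartite graph with $2k$ vertices has at least $e^{kd\Lambda(\pi/d)/\pi}$ perfect matchings. For $d=3$ this is $(1.3813\ldots)^k$, and the constant is best possible.*

Without planarity, the optimal constant is Schrijver's $(d-1)^{d-1}/d^{d-2}$ [18]. It equals $4/3$ for $d=3$ and is asymptotic to $d/e$. The constant in Theorem 3 is asymptotic to $ed/(2\pi)$.

Let $\langle K\rangle_r$ be the Kashaev invariant, that is, the normalized $r$-th coloured Jones polynomial evaluated at $e^{2\pi i/r}$ [8, 13].

**Theorem 4.** *If a link $K$ has a connected diagram with Tait graph $G$, then $|\langle K\rangle_r|\le\tau(G)^{r-1}$ for all $r\ge2$. In particular, for a non-split alternating link,*
$$|\langle K\rangle_r|\le(\det K)^{r-1}.$$

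Thus Kashaev's volume conjecture for a hyperbolic alternating link $K$ implies $\operatorname{vol}(K)\le2\pi\log\det K$. This is the non-strict form of the Vol-Det conjecture of [4]. We do not prove that conjecture unconditionally.

### Method

We superpose $N$ perfect matchings and weight each superposition by a power of $q=e^{i\pi/(N+1)}$. When the edge multiplicities are fixed, the weighted sum is an explicit product (Section 2). Theorems 3 and 4 follow from this and the triangle inequality.

For an upper bound we must control the cancellation caused by the phases. For spanning trees, the phase splits into one term for each edge of $G$ (Section 3). This lets us realize the weighted sums as inner products in a tensor product of Hilbert spaces, with one factor for each edge. The Cauchy–Schwarz inequality, applied to a suitable vector, then gives the sharp constant (Sections 4 and 5).

The only non-elementary outside input to the proof of Theorem 1 is Temperley's bijection.

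## 2. A product formula

Fix $N\ge1$ and put
$$r=N+1,\qquad q=e^{i\pi/r},\qquad [j]=\frac{q^j-q^{-j}}{q-q^{-1}},\qquad \{n\}!=\prod_{j=1}^n2\sin\frac{\pi j}{r}.$$
Write $[n]!=[1]\cdots[n]$. We have $[N]=1$ and $\{N\}!=r$. Comparing a sum with an integral gives, uniformly for $0\le n\le N$,
$$\log\{n\}!=-\frac r\pi\Lambda\Big(\frac{\pi n}r\Big)+O(\log r).\tag{2}$$

Let $\Gamma$ be a bipartite graph embedded in the oriented sphere, and mark a point $\infty$ not on $\Gamma$. Orient the edges from white to black. An oriented simple cycle $\gamma$ has $\operatorname{sgn}\gamma=+1$ if $\infty$ lies on its right, and $\operatorname{sgn}\gamma=-1$ otherwise. Its *inside* is the side not containing $\infty$.

For perfect matchings $M,M'$, the difference $M-M'$ is a disjoint union of oriented cycles. These traverse edges of $M$ forwards and edges of $M'$ backwards; common edges cancel. Define
$$\rho(M,M')=\sum_{\gamma\text{ in }M-M'}\operatorname{sgn}\gamma,\qquad R(M_1,\dots,M_s)=\sum_{j<l}\rho(M_j,M_l).$$
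Note that $\rho$ is antisymmetric.

**Theorem 5.** *Suppose $\Gamma$ has $k$ white and $k$ black vertices. Let $n:E(\Gamma)\to\mathbb Z_{\ge0}$ have sum $N$ at every vertex. Then*
$$\sum_{M_1+\dots+M_N=n}q^{R(M_1,\dots,M_N)}=\frac{r^k}{\prod_e\{n_e\}!}.\tag{3}$$

For general $q$, the left side is the web evaluation of Murakami, Ohtsuki and Yamada [14], in the form given by Robert [16]. See [6] for its relation to dimers. The factorization at our value of $q$ reflects the familiar fact that all simple objects of $SU(N)$ at level one are invertible. It is also analogous to Glynn's formula for $\det^{p-1}$ modulo $p$ [7]. We give an elementary proof, using exchanges of adjacent colours as in Robert's approach.

### 2.1. Locality

Mark one corner at each white vertex $w$. Order the edges at $w$ counterclockwise, starting from that corner. Let $\varepsilon_w(e,e')$ be $1$, $0$ or $-1$ according as $e$ precedes, equals or follows $e'$. For a face $f$ with $|f|$ sides and $\kappa(f)$ marked corners, put
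$$\alpha(f)=1-\tfrac12|f|+2\kappa(f).$$

**Lemma 6.** *Let $\Gamma$ be connected. Let $\gamma$ be an oriented simple cycle with equally many black and white vertices strictly inside. Then*
$$\operatorname{sgn}\gamma=\operatorname{sgn}\gamma\sum_{f\text{ inside }\gamma}\alpha(f)+\sum_{\text{white }w\in\gamma}\varepsilon_w(e_w^{\rm out},e_w^{\rm in}),$$
*where $\gamma$ enters $w$ along $e_w^{\rm in}$ and leaves along $e_w^{\rm out}$.*

*Proof.* Reversing $\gamma$ negates every term, so assume $\operatorname{sgn}\gamma=1$. Suppose $\gamma$ has length $2s$, with $2I$ vertices, $E$ edges and $F$ faces strictly inside. Let $j$ be the number of white vertices on $\gamma$ whose marked corner is inside.

Euler's formula gives $2I-E+F=1$. The inside faces have $2E+2s$ sides and $I+j$ marked corners in total. Hence
$$\sum_f\alpha(f)=F-E-s+2I+2j=1-s+2j.$$
The term $\varepsilon_w(e_w^{\rm out},e_w^{\rm in})$ is $-1$ when the marked corner lies on the left of $\gamma$, that is, inside. Otherwise it is $+1$. These terms therefore sum to $s-2j$. ∎

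The lemma applies to every cycle of $M-M'$, because $M$ matches the vertices inside such a cycle among themselves. When we sum over these cycles, the coefficient of $\alpha(f)$ is the winding number of $M-M'$ around $f$. This is a signed count of crossings with a fixed path from $f$ to $\infty$, so it is linear in $M-M'$. Thus
$$\rho(M,M')=\ell(M)-\ell(M')+\sum_w\varepsilon_w(M(w),M'(w)),$$
where $\ell$ is linear and $M(w)$ is the edge of $M$ at $w$. Treating components separately, we obtain for any $\Gamma$:

$(*)$ *For fixed $M''$, the sum $\rho(M,M'')+\rho(M',M'')$ depends only on $M+M'$.*

### 2.2. Regular graphs

Let $H$ be an $N$-regular plane bipartite graph. A *colouring* of $H$ is an ordered partition $(M_1,\dots,M_N)$ of its edges into perfect matchings. Put
$$\langle H\rangle=\sum_{\text{colourings}}q^{R}.$$

**Proposition 7.** *If $H$ has $k$ white vertices, then $\langle H\rangle=([N]!)^k$.*

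*Proof.* The case $N=1$ is trivial, so let $N\ge2$. For $1\le a\le N$ put $d_a=q^{N+1-2a}$. Then
$$\sum_ad_a=\sum_ad_a^{-1}=[N]=1.$$

Exchanging the colours $j$ and $j+1$ along one cycle $\gamma$ of $M_j-M_{j+1}$ changes $R$ by $-2\operatorname{sgn}\gamma$. Indeed, it reverses $\gamma$, and by $(*)$ the total contribution of the other pairs of colours is unchanged.

Call an edge *positive* if the face containing $\infty$ is on its right, and *negative* if that face is on its left. A cycle traversing a positive edge forwards has sign $+1$. A cycle traversing a negative edge forwards has sign $-1$.

**Step 1: $\langle H\rangle$ does not depend on the position of $\infty$.**

Let $e$ be positive, and let $A_a$ be the contribution of the colourings in which $e$ has colour $a$. Exchanging colours along the cycle through $e$ gives $A_{a+1}=q^{-2}A_a$. Hence $A_a=xd_a$ for some $x$, and $\langle H\rangle=x$.

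Now move $\infty$ across $e$. Exactly the cycles through $e$ change sign. If $e$ has colour $a$, then $R$ changes by $-2(N-a)+2(a-1)$, so $A_a$ is multiplied by $d_a^{-2}$. The new total is $x\sum_a d_a^{-1}=x$. Such moves and their inverses connect all faces.

**Step 2: $\langle H\rangle$ is invariant under switching two edges.**

Let $e=w_1b_1$ and $h=w_2b_2$ be distinct positive edges. In the face containing $\infty$, choose a thin band that contains $\infty$ and joins a short segment of $e$ to a short segment of $h$. Delete the two segments and add the other two sides of the band. This *switch* replaces $e,h$ by $e'=w_1b_2$ and $h'=w_2b_1$.

The result is an $N$-regular plane bipartite graph $H'$ in which $e'$ and $h'$ are negative. To see this, picture the band as a square centred at $\infty$, with $e$ going up its left side and $h$ going down its right side. Then $e'$ runs rightwards along the bottom and $h'$ runs leftwards along the top.

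Let $A_{ab}$ be the contribution to $\langle H\rangle$ of the colourings in which $e,h$ have colours $a,b$. We claim that, for some $x$ and $y$,
$$A_{ab}=y\,d_ad_b+\delta_{ab}\,x\,d_a.\tag{4}$$

If $b\notin\{j,j+1\}$, an exchange gives $A_{j+1,b}=q^{-2}A_{j,b}$. The same holds in the second index. Therefore $A_{ab}/(d_ad_b)$ is constant on $\{a<b\}$ and constant on $\{a>b\}$.

Next consider the colourings in which both colours lie in $\{j,j+1\}$. We list their contributions to
$$(A_{j,j},\ A_{j,j+1},\ A_{j+1,j},\ A_{j+1,j+1}).$$

* If $e$ and $h$ lie on different cycles of $M_j-M_{j+1}$, we can exchange colours on the two cycles independently. These colourings contribute $(q^2Y,\,Y,\,Y,\,q^{-2}Y)$ for some $Y$.
* If $e$ and $h$ lie on the same cycle, they have the same colour, since both are positive. These colourings contribute $(qX,\,0,\,0,\,q^{-1}X)$ for some $X$.

Thus the two constants above are equal; call their value $y$. Then $Y=yd_jd_{j+1}$, and
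$$A_{j,j}-yd_j^2=qX,\qquad A_{j+1,j+1}-yd_{j+1}^2=q^{-1}X.$$
So $(A_{aa}-yd_a^2)/d_a$ is independent of $a$, which proves (4). Summing (4) gives $\langle H\rangle=x+y$.

The same argument applies to the negative edges $e',h'$, with $q$ replaced by $q^{-1}$. The corresponding contributions are
$$A'_{ab}=y'd_a^{-1}d_b^{-1}+\delta_{ab}\,x'd_a^{-1},$$
and $\langle H'\rangle=x'+y'$.

Colourings of $H$ in which $e,h$ both have colour $a$ correspond bijectively to colourings of $H'$ in which $e',h'$ both have colour $a$. Fix $j\ne a$. In $M_a-M_j$, the switch either turns one cycle of sign $+1$ into two cycles of sign $-1$, or turns two cycles of sign $+1$ into one cycle of sign $-1$. In both cases $\rho(M_a,M_j)$ drops by $3$.

Hence $R$ changes by $-3(N-a)+3(a-1)$, and $A'_{aa}=d_a^{-3}A_{aa}$. After multiplication by $d_a^2$, this reads
$$y'+x'd_a=x+yd_a\qquad(1\le a\le N).$$
Since $d_1\ne d_2$, we get $x'=y$ and $y'=x$. Therefore $\langle H'\rangle=\langle H\rangle$.

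By symmetry the same holds for two negative edges. By Step 1, we may switch any two edges that have a common face on the same side.

**Step 3: reduction to two vertices.**

If $k=1$, then $H$ consists of $N$ parallel edges, and
$$\langle H\rangle=\sum_{\sigma\in S_N}q^{\binom N2-2\operatorname{inv}\sigma}=[N]!.$$
The evaluation is multiplicative over components. So, by induction on $k$, we may assume that $H$ is connected and $k>1$.

A *bundle* is a sequence of parallel edges in which consecutive edges bound a two-sided face. Take a largest bundle, with endpoints $w$ and $b$. It has fewer than $N$ edges. Let $g$ be an outermost edge of the bundle. The face on its outer side has consecutive boundary edges $e,g,h$, where $e$ meets $w$, $h$ meets $b$, and neither belongs to the bundle.

By maximality, $e\ne h$. Since $H$ is bipartite, this face lies on the same side of $e$ and $h$. Switch them along a band running beside $g$. This enlarges the bundle and preserves the evaluation. After finitely many such switches the graph becomes disconnected, and the induction hypothesis applies. ∎

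*Proof of Theorem 5.* Form $H$ by replacing each edge $e$ of $\Gamma$ with $n_e$ nearby parallel copies. A colouring of $H$ consists of a sequence with $M_1+\dots+M_N=n$ and, for each $e$, an assignment of the $n_e$ colours using $e$ to its copies.

The cycles for a pair of colours $j<l$ are those of $M_j-M_l$, slightly displaced, together with a thin two-cycle for each $e\in M_j\cap M_l$. The sign of this two-cycle records the order of the two copies. Summing over assignments therefore multiplies the left side of (3) by $\prod_e[n_e]!$.

By Proposition 7, the left side of (3) equals $([N]!)^k/\prod_e[n_e]!$. Since $\sum_en_e=kN$, the powers of $2\sin(\pi/r)$ cancel, and this equals $(\{N\}!)^k/\prod_e\{n_e\}!$. ∎

## 3. Spanning trees

Let $G$ be a connected plane graph with $m\ge1$ edges. Superpose $G$ and its dual to obtain a connected plane bipartite graph $\Gamma^+$. Its black vertices are the vertices and faces of $G$. Its white vertices are the edges of $G$. Each white vertex has degree four, and each face has four sides and two white corners.

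Put $\infty$ in a face of $\Gamma^+$. The two black vertices of that face are a vertex $v_0$ and a face $f_0$ of $G$. Delete them to obtain $\Gamma$, which has $m$ vertices of each colour.

Temperley's bijection [11] identifies the spanning trees $T$ of $G$ with the perfect matchings of $\Gamma$. An edge in $T$ is matched to its endpoint farther from $v_0$ in $T$. An edge outside $T$ is matched to its adjacent face farther from $f_0$ in the dual tree. We transfer $\rho$ and $R$ to trees through this bijection.

At each white vertex $e$, label the four edges of $\Gamma^+$ counterclockwise by
$$(1,1),\quad(-1,1),\quad(-1,-1),\quad(1,-1),$$
so that the two halves of $e$ receive the labels $\pm(1,1)$. Let $V$ be this set of four vectors. Let $v_e(T)\in V$ be the label of the matched edge at $e$. Thus
$$e\in T\iff v_e(T)=\pm(1,1).$$
The two coordinates of $v_e(T)$ record the direction of $e$ in Bernardi's tree-orientation [1] and in its mirror-image version.

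Write $(a,b)\wedge(a',b')=ab'-a'b$.

**Lemma 8.** *For all spanning trees $T$ and $T'$,*
$$\rho(T,T')=\frac14\sum_{e\in E(G)}v_e(T)\wedge v_e(T').$$

*Proof.* Let $\gamma$ be a cycle in the difference of the two matchings. The vertices $v_0$ and $f_0$ lie outside $\gamma$, since they border the face of $\Gamma^+$ containing $\infty$. So Lemma 6 applies to $\gamma$ in $\Gamma^+$.

Average that lemma over all choices of marked corners. The average of $\alpha(f)$ is $1-2+2\cdot\frac24=0$.

The average of $\varepsilon_w(v,v')$ is $\frac12$ if $v'$ immediately follows $v$ counterclockwise. It is $-\frac12$ if $v'$ immediately precedes $v$, and $0$ otherwise. In every case it equals $\frac14v\wedge v'$. Now sum over $\gamma$. ∎

## 4. A vector for one edge

Fix $c>0$. For $v\in V$, put $c_v=c$ if $v=\pm(1,1)$, and $c_v=1$ otherwise. On the strip $|\operatorname{Im}z|<\pi/2$, define
$$F(z)=\operatorname{Li}_2(ice^z)+\operatorname{Li}_2(ice^{-z})+\frac{z^2}2,\qquad \Phi=\frac1\pi\operatorname{Im}F.$$
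Here $\operatorname{Li}_2(\zeta)=-\int_0^\zeta\log(1-t)\,dt/t$ is the principal branch of the dilogarithm. Both arguments lie in the upper half-plane, so $F$ is holomorphic. It is even, and
$$\Phi(0)=\frac2\pi\operatorname{Ti}(c).$$

The next lemma computes a partial Legendre transform of the domino entropy of Cohn, Kenyon and Propp [5]. What matters for us is that the answer is harmonic.

**Lemma 9.** *For real $x$ and $|t|<1$,*
$$\Phi\Big(x-\frac{i\pi t}2\Big)=\max_p\sum_{v=(a,b)\in V}\Big(\frac1\pi\Lambda(\pi p_v)+p_v\log c_v+\frac{ax}2p_v\Big),\tag{5}$$
*where $p$ runs over the probability vectors on $V$ with $\sum_{v=(a,b)}b\,p_v=t$. Consequently, throughout the strip,*
$$\Phi(z)\ge\tfrac12|\operatorname{Re}z|-|\log c|.\tag{6}$$

*Proof.* We first show that, for $0<\varphi<\pi$ and $s>0$,
$$\max_{0\le\theta\le\varphi}\big(\Lambda(\theta)+\Lambda(\varphi-\theta)+\theta\log s\big)=\Lambda(\varphi)+\operatorname{Im}\operatorname{Li}_2(se^{i(\pi-\varphi)}).\tag{7}$$
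The derivative in $\theta$ of the expression being maximized is $\log\big(s\sin(\varphi-\theta)/\sin\theta\big)$. It is strictly decreasing and vanishes at $\theta=\arg(1+se^{i\varphi})$. Thus both sides of (7) have derivative $\arg(1+se^{i\varphi})$ with respect to $\log s$. Both tend to $\Lambda(\varphi)$ as $s\to0$. This proves (7).

Put $y=\pi t/2$, $z=x-iy$ and $\varphi_\pm=\pi/2\pm y$. The constraints in (5) say that the two vectors with $b=\pm1$ have total mass $\varphi_\pm/\pi$. So the maximization splits into two independent problems.

For $b=1$, apply (7) with $\theta=\pi p_{(1,1)}$ and $s=ce^x$. For $b=-1$, apply it with $\theta=\pi p_{(-1,-1)}$ and $s=ce^{-x}$. After multiplication by $\pi$, the two maxima are
$$\Lambda(\varphi_+)+\operatorname{Im}\operatorname{Li}_2(ice^z)-\frac{\varphi_+x}2,\qquad
\Lambda(\varphi_-)+\operatorname{Im}\operatorname{Li}_2(ice^{-z})+\frac{\varphi_-x}2.$$
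Now $\Lambda(\varphi_+)+\Lambda(\varphi_-)=0$ and $(\varphi_--\varphi_+)x/2=-xy=\operatorname{Im}(z^2/2)$. So the sum is $\operatorname{Im}F(z)$, which proves (5).

For (6), choose $a\in\{\pm1\}$ with $ax=|x|$, and take $p$ supported on $(a,1)$ and $(a,-1)$. The two $\Lambda$ terms cancel. ∎

Let $N\ge2$, $r=N+1$ and $\hbar=\pi/r$, and interpret $q^s$ as $e^{i\hbar s}$. Define
$$\psi(z)=\exp\Big(\frac{i(r+1)}{2\pi}F(z)\Big),\qquad\text{so that}\qquad|\psi|^2=e^{-(r+1)\Phi}.$$
For $u=(a,b)\in\mathbb R^2$, set
$$\mu(u)=\int_{\mathbb R}e^{ax/2}\,\big|\psi(x-i\hbar b/2)\big|^2\,dx\qquad(\|u\|_\infty\le N),$$
$$\psi_u(x)=e^{ax/2-i\hbar ab/4}\,\psi(x-i\hbar b)\qquad(\|u\|_\infty\le N/2).$$
All arguments lie in the strip. By (6), the integrand is $O(e^{-|x|})$. Hence $0<\mu(u)<\infty$, and $\psi_u\in L^2(\mathbb R)$ with $\|\psi_u\|^2=\mu(2u)$. Our inner products are conjugate-linear in the first variable.

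**Lemma 10.** *For $\|u\|_\infty,\|u'\|_\infty\le N/2$,*
$$\langle\psi_u,\psi_{u'}\rangle=q^{\,u\wedge u'/4}\,\mu(u+u').\tag{8}$$
*Moreover, $\mu(v)\ge\mu(0)$ for every $v\in V$.*

*Proof.* Let $u=(a,b)$, $u'=(a',b')$ and $\psi^*(z)=\overline{\psi(\bar z)}$. The inner product is
$$e^{i\hbar(ab-a'b')/4}\int_{\mathbb R}e^{(a+a')x/2}\,\psi^*(x+i\hbar b)\,\psi(x-i\hbar b')\,dx.$$
Shift the contour by $i\hbar(b'-b)/2$. The arguments stay in the strip during the shift, and (6) gives uniform exponential decay.

After the shift, the last two factors multiply to $|\psi(x-i\hbar(b+b')/2)|^2$. The total phase is $\hbar/4$ times
$$ab-a'b'+(a+a')(b'-b)=ab'-a'b.$$
This proves (8).

Since $\psi$ is even, $\mu(-v)=\mu(v)$. By (8) and Cauchy–Schwarz,
$$\mu(0)=\langle\psi_{-v/2},\psi_{v/2}\rangle\le\sqrt{\mu(-v)\mu(v)}=\mu(v).\qquad∎$$

For nonnegative integers $\nu=(\nu_v)_{v\in V}$ with sum $N$, define
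$$B(\nu)=r\prod_{v\in V}\frac{c_v^{\nu_v}}{\{\nu_v\}!}\ \cdot\ \mu\Big(\sum_{v\in V}\nu_vv\Big).$$

**Lemma 11.** *As $N\to\infty$ with $c$ fixed,*
$$\sum_\nu B(\nu)\le e^{o(N)},\qquad \mu(0)\ge e^{-N\Phi(0)-o(N)}.$$

*Proof.* Write $\sum_v\nu_vv=(a,b)$, and put $p_v=(\nu_v+\frac14)/r$. This is a probability vector. Its mean is exactly $(a,b)/r$, because the four vectors of $V$ sum to zero.

By (2) and the uniform continuity of $\Lambda$,
$$\log\Big(r\prod_v\frac{c_v^{\nu_v}}{\{\nu_v\}!}\Big)=r\sum_v\Big(\frac1\pi\Lambda(\pi p_v)+p_v\log c_v\Big)+o(N),$$
uniformly in $\nu$. Now apply (5) with $t=b/r$. For every real $x$, the right side is at most
$$r\,\Phi(x-i\hbar b/2)-\frac{ax}2+o(N),$$
with the same error term. Inserting this into the integral defining $\mu$ and using (6), we get
$$B(\nu)\le e^{o(N)}\int_{\mathbb R}e^{-\Phi(x-i\hbar b/2)}\,dx\le 4e^{|\log c|}\,e^{o(N)}.$$
There are at most $r^4$ choices of $\nu$, which gives the first bound.

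For the second bound, restrict the integral defining $\mu(0)$ to $0\le x\le1/N$. On this interval, $\Phi(x)=\Phi(0)+O(1/N)$. ∎

## 5. Proof of the upper bounds

*Proof of Theorem 1.* We may assume that $G$ has an edge. Fix a plane embedding, and write $c(T)=\prod_{e\in T}c_e$ and $Z=\sum_Tc(T)$. Let $N\ge2$ be a power of two. For each edge $e$, let $\Phi^e,\psi^e,\mu^e,B^e$ be the objects of Section 4 with $c=c_e$.

For a sequence of spanning trees $\mathbf T=(T_1,\dots,T_j)$, put
$$c(\mathbf T)=\prod_{l=1}^jc(T_l),\qquad u_e(\mathbf T)=\sum_{l=1}^jv_e(T_l).$$
Define numbers $S_j$ and vectors $\Psi_j\in\bigotimes_eL^2(\mathbb R)$ by summing over sequences of length $j$:
$$S_j=\sum_{\mathbf T}c(\mathbf T)\,q^{R(\mathbf T)}\prod_e\mu^e(u_e(\mathbf T))\qquad(0\le j\le N),$$
$$\Psi_j=\sum_{\mathbf T}c(\mathbf T)\,q^{R(\mathbf T)}\bigotimes_e\psi^e_{u_e(\mathbf T)}\qquad(0\le j\le N/2).$$

**A lower bound for $S_N$.** We claim that
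$$\langle\Psi_j,\Psi_l\rangle=S_{j+l}.\tag{9}$$
Expand the left side using (8). The term indexed by $\mathbf T$ and $\mathbf T'$ carries the power of $q$ with exponent
$$-R(\mathbf T)+R(\mathbf T')+\frac14\sum_eu_e(\mathbf T)\wedge u_e(\mathbf T').$$
By Lemma 8 and the antisymmetry of $\rho$, this exponent equals $R(T_j,\dots,T_1,T'_1,\dots,T'_l)$. The remaining factors are those attached to this concatenated sequence in $S_{j+l}$. This proves (9).

By Lemma 10,
$$S_1=\sum_Tc(T)\prod_e\mu^e(v_e(T))\ \ge\ Z\prod_e\mu^e(0)=ZS_0>0.$$
By (9) and Cauchy–Schwarz, $|S_j|^2\le S_0S_{2j}$ for $j\le N/2$. Applying this with $j=1,2,4,\dots,N/2$ gives
$$Z^N\le(S_1/S_0)^N\le S_N/S_0.\tag{10}$$

**An upper bound for $S_N$.** Group the sequences in $S_N$ by their multiplicities
$$\nu_{e,v}=\#\{l:v_e(T_l)=v\}.$$
These are the edge multiplicities of the superposed perfect matchings of $\Gamma$, with value zero on the deleted edges of $\Gamma^+$. They determine $c(\mathbf T)$ and every $u_e(\mathbf T)$.

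By Theorem 5, the sum of $q^{R(\mathbf T)}$ over one group is
$$\prod_e\frac{r}{\prod_v\{\nu_{e,v}\}!}.$$
So that group contributes exactly $\prod_eB^e(\nu_e)$ to $S_N$. Every $B^e(\nu)$ is positive. We may therefore drop all compatibility conditions between different edges, and Lemma 11 gives
$$S_N\le\prod_e\sum_\nu B^e(\nu)\le e^{o(N)}.$$
Here $G$ and its weights are fixed while $N\to\infty$.

Lemma 11 also gives $S_0\ge\exp\big(-N\sum_e\Phi^e(0)-o(N)\big)$. Insert both estimates in (10), take $N$-th roots, and let $N\to\infty$. We obtain
$$\log Z\le\sum_e\Phi^e(0)=\frac2\pi\sum_e\operatorname{Ti}(c_e).\qquad∎$$

*Proof of Corollary 2.* Taking all weights equal to $c$ gives
$$\log\tau(G)\le\frac{2m}\pi\operatorname{Ti}(c)-(n-1)\log c.\tag{11}$$

The choice $c=1$ gives part 1 with a weak inequality. Suppose equality held for some $G$. Then $\tau(G)>1$, so $G$ has an edge $xy$ that is not a loop. Join $k\ge2$ copies of $G$ in a ring, identifying $y$ in each copy with $x$ in the next. The result is planar, has $km$ edges, and has at least $k\,\tau(G)^{k-1}$ spanning trees. The weak inequality would then give $k\le\tau(G)$ for all $k$, which is impossible.

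Part 2 follows from (11) and (1) with $c=\tan\theta$. In the endpoint cases $\theta=0$ and $\theta=\pi/2$, both sides vanish.

For part 3, a simple planar graph has $m\le3(n-1)$. Take $c=\tan(\pi/6)$ in (11), and use $\Lambda(\pi/6)=\frac32\Lambda(\pi/3)$. This gives
$$\log\tau(G)\le(n-1)\,\frac6\pi\Big(\Lambda\big(\tfrac\pi6\big)+\Lambda\big(\tfrac\pi3\big)\Big)=(n-1)\log\lambda.$$
If $G$ is also triangle-free, then $m\le2(n-1)$, and part 1 applies.

The determinant of a link with a connected diagram is the absolute value of a signed count of the spanning trees of its Tait graph [4, §2]. That graph has one edge for each crossing. A link with a disconnected diagram has determinant zero. This proves the bound for links.

Finally, for large boxes in the square and triangular lattices, $\frac1n\log\tau$ tends to $4C/\pi$ and $\log\lambda$ respectively [12, 19]. So the constants in parts 1 and 3 are optimal. The constant for links is optimal by [4]. ∎

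Applied to an exhaustion of a periodic planar graph, part 1 also proves the upper bound in [3, Conjecture 1].

## 6. Perfect matchings and the Kashaev invariant

*Proof of Theorem 3.* Rational points are dense in the polytope of fractional perfect matchings. By continuity, we may assume that $p$ is rational. Let $N$ be a multiple of its denominators, and put $n=Np$. Let $Z$ be the weighted sum over perfect matchings, and let $2k$ be the number of vertices. Since $|q|=1$, Theorem 5 gives
$$Z^N\ \ge\ \prod_ec_e^{n_e}\cdot\#\{(M_1,\dots,M_N):M_1+\dots+M_N=n\}\ \ge\ r^k\prod_e\frac{c_e^{n_e}}{\{n_e\}!}.$$
Take logarithms, divide by $N$, and let $N\to\infty$ using (2). This proves the inequality. For a $d$-regular graph, take $p_e=1/d$.

It remains to prove optimality for $d=3$. Cut each face of the octahedron into $s^2$ triangles in the standard way, and take the dual graph. It is cubic, planar and bipartite, and all but six of its faces are hexagons. By Kasteleyn's theorem, its number of perfect matchings is $|\det A_s|$ for a signed $k\times k$ bipartite adjacency matrix $A_s$.

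On a simply connected patch of hexagons, all the signs can be made positive by changing the signs of rows and columns. Counting closed walks therefore shows that, as $s\to\infty$, the empirical spectral measure of $A_sA_s^{\mathsf T}$ converges to the law of $|1+z+w|^2$. Here $z$ and $w$ are independent and uniform on the unit circle. The logarithm is upper semicontinuous and bounded above on $[0,9]$, so
$$\limsup_{s\to\infty}\frac1k\log|\det A_s|\le\mathbb E\log|1+z+w|=\frac3\pi\Lambda\Big(\frac\pi3\Big).$$
The last equality is Smyth's evaluation [20]. ∎

*Proof of Theorem 4.* We may assume that the diagram has $m\ge1$ crossings. Put $N=r-1$. We recall the standard state sum for $\langle K\rangle_r$ [13, 15, 22].

Cut the diagram open at a point of an arc. Draw it so that both ends, and both strands at every crossing, point vertically downwards. Each arc between crossings or free ends then has an integer counterclockwise rotation number.

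A *state* labels the ends of the arcs by elements of $\mathbb Z/r$. The two free ends have label $0$, and the label drops along each arc by its rotation number. Suppose the labels at a crossing, read clockwise from the top left, are $j_1,j_2,j_3,j_4$. Its top, right, bottom and left corners receive the residues in $\{0,\dots,N\}$ of
$$j_1-j_2,\qquad j_2-j_3,\qquad j_3-j_4-1,\qquad j_4-j_1.$$
Write $n_\xi$ for the value of a corner $\xi$. The weight of a state is zero unless the four values sum to $N$ at every crossing. In that case its absolute value is
$$\frac{r^m}{\prod_\xi\{n_\xi\}!}.\tag{12}$$
Up to a factor of modulus one, $\langle K\rangle_r$ is the sum of the weights of all states.

Consider a state of nonzero weight. We claim that its corner values sum to $N$ in every bounded region, and vanish in the two unbounded regions. This is Yokota's observation [22, Lemma 2]. We include the argument for a general diagram.

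Traverse the boundary of a bounded region counterclockwise. Each corner value is congruent to the incoming label minus the outgoing label, with an extra $-1$ at a bottom corner. So the sum of the values is congruent to $-t-b$, where $t$ is the total rotation of the traversed arcs and $b$ is the number of bottom corners.

Top and bottom corners alternate along the boundary, since they are the places where the traversal switches between following and opposing the orientation of the link. Each contributes half a turn, while side corners contribute none. Hence $t+b=1$. The sum of the values is therefore congruent to $-1$ modulo $r$, so it is at least $N$. There are $m$ bounded regions, and the sum of all corner values is $mN$. The claim follows.

The corners of the diagram are the edges of the graph $\Gamma^+$ built from the Tait graph $G$. The two unbounded regions serve as $v_0$ and $f_0$. So the claim says that $n$ is a function on $E(\Gamma)$ with sum $N$ at every vertex. Since the diagram is connected, $n$ determines the state. By (12) and Theorem 5,
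$$|\langle K\rangle_r|\le\sum_n\frac{r^m}{\prod_\xi\{n_\xi\}!}=\sum_{T_1,\dots,T_N}q^{R(T_1,\dots,T_N)}\le\tau(G)^N.$$
For a connected alternating diagram, $\tau(G)=\det K$. ∎

## References

1. O. Bernardi, *Bijective counting of tree-rooted maps and shuffles of parenthesis systems*, Electron. J. Combin. 14 (2007), R9.
2. K. Buchin and A. Schulz, *On the number of spanning trees a planar graph can have*, ESA 2010; arXiv:0912.0712.
3. A. Champanerkar and I. Kofman, *Geometric bounds for spanning tree entropy of planar lattice graphs*, arXiv:2505.05688.
4. A. Champanerkar, I. Kofman and J. Purcell, *Geometrically and diagrammatically maximal knots*, J. London Math. Soc. 94 (2016); arXiv:1411.7915.
5. H. Cohn, R. Kenyon and J. Propp, *A variational principle for domino tilings*, J. Amer. Math. Soc. 14 (2001).
6. D. Douglas, R. Kenyon, N. Ovenhouse, S. Panitch and S. Tata, *A quantum N-dimer model*, arXiv:2510.07543.
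7. D. Glynn, *The conjectures of Alon–Tarsi and Rota in dimension prime minus one*, SIAM J. Discrete Math. 24 (2010).
8. R. Kashaev, *The hyperbolic volume of knots from the quantum dilogarithm*, Lett. Math. Phys. 39 (1997).
9. R. Kenyon, *Tiling a rectangle with the fewest squares*, J. Combin. Theory Ser. A 76 (1996); arXiv:math/9411215.
10. R. Kenyon, *The Laplacian and Dirac operators on critical planar graphs*, Invent. Math. 150 (2002).
11. R. Kenyon, J. Propp and D. Wilson, *Trees and matchings*, Electron. J. Combin. 7 (2000), R25.
12. R. Lyons, *Asymptotic enumeration of spanning trees*, Combin. Probab. Comput. 14 (2005).
13. H. Murakami and J. Murakami, *The colored Jones polynomials and the simplicial volume of a knot*, Acta Math. 186 (2001).
14. H. Murakami, T. Ohtsuki and S. Yamada, *Homfly polynomial via an invariant of colored plane graphs*, Enseign. Math. 44 (1998).
15. T. Ohtsuki, *On the asymptotic expansion of the Kashaev invariant of the $5_2$ knot*, Quantum Topol. 7 (2016).
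16. L.-H. Robert, *A new way to evaluate MOY graphs*, arXiv:1512.02370.
17. G. Rote, *The number of spanning trees in a planar graph*, Oberwolfach Rep. 2 (2005), 969–973.
18. A. Schrijver, *Counting 1-factors in regular bipartite graphs*, J. Combin. Theory Ser. B 72 (1998).
19. R. Shrock and F. Y. Wu, *Spanning trees on graphs and lattices in d dimensions*, J. Phys. A 33 (2000).
20. C. Smyth, *On measures of polynomials in several variables*, Bull. Austral. Math. Soc. 23 (1981).
21. A. Stoimenow, *Maximal determinant knots*, Tokyo J. Math. 30 (2007).
22. Y. Yokota, *On the volume conjecture for hyperbolic knots*, arXiv:math/0009165.
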